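\documentclass[aip,jmp,amsmath,amssymb,reprint,onecolumn]{revtex4-2}
\usepackage{amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\bS}{\mathbf S}
\newcommand{\bC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{A Gapped Spin Liquid for the Heisenberg Antiferromagnet on Decorated Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nearest-neighbor spin-$1/2$ Heisenberg antiferromagnet with all couplings equal to one, and ask whether there is a lattice on which it is a gapped, topologically ordered spin liquid. We prove that there is. On a suitable two-dimensional periodic graph, the model has a spectral gap uniform in the volume, and its ground states on the torus are four exactly degenerate, locally indistinguishable singlets with the topological order of the toric code. More generally, every CSS code with checks of bounded size and bounded overlap is realized in this way on a graph of bounded degree. As in the work of Lucia and Young on AKLT models, the small parameter that the Hamiltonian lacks is supplied by decorating the edges of the graph.
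\end{abstract}

\maketitle

\section{Introduction}

The spin-$1/2$ Heisenberg antiferromagnet on a simple graph $G=(V,E)$,
\begin{equation}\label{eq:HG}
H_G=\sum_{\{x,y\}\in E}\bS_x\cdot\bS_y ,
\end{equation}
is the basic model of quantum magnetism. In 1973, Anderson proposed that on a frustrated lattice its ground state can be a liquid of singlets rather than a magnetically ordered state \cite{Anderson}. The simplest gapped liquids of this kind are now understood to have the $\mathbb Z_2$ topological order of the toric code \cite{ReadSachdev,Kitaev03}. To our knowledge, no lattice is known on which \eqref{eq:HG} provably has this order. For the most studied candidate, the kagome lattice, recent numerical work points instead to a gapless state \cite{Raikos}.

Progress has come from changing the Hamiltonian. Kitaev's honeycomb model \cite{Kitaev06} has two-body interactions, but is not rotation invariant. The rotation-invariant models of Refs.~\onlinecite{RMS,Seidel,Wang,ZWS} contain terms acting on more than two spins. The recent gap theorem of Ref.~\onlinecite{Xu} concerns quantum dimers rather than spins. In another direction, Heisenberg interactions with freely chosen couplings can simulate any finite spin system \cite{CM,PM,CMP}, but the couplings then grow with the volume. With bounded couplings, the general error estimate for such simulations is extensive \cite{BDLT}, and it controls neither the gap nor the degeneracy.

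Hence, it is natural to ask whether the choice of the graph alone can produce a gapped spin liquid. One difficulty is that \eqref{eq:HG} has no parameter in which to expand. The same is true of AKLT models, for which a parameter was introduced in Ref.~\onlinecite{ALLNY} by decorating each edge with a chain of $n$ sites. Lucia and Young \cite{LY} showed that a large enough decoration yields a gap on any graph of bounded degree. They treated vertices of large degree exactly, using the Casimir operator and an expansion in products of $\bS_x\cdot\bS_y$ over matchings. Decoration was used earlier, in perturbation theory, by Raman, Moessner and Sondhi \cite{RMS}.

In this work, we carry this idea over to \eqref{eq:HG}. We decorate an edge with the complete bipartite graph $K_{n,n}$, which is diagonalized by Casimir operators and transmits an exchange coupling of order $1/n$. An induction over matchings then produces any real, rotation-invariant interaction on a finite block of spins. We assemble such blocks into a graph whose ground state space is a prescribed quantum code, with a gap uniform in the volume; see Theorem~\ref{thm:main}.

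The gap argument of Ref.~\onlinecite{LY} needs frustration-freeness, which is not available here. We replace it by an exact symmetry: every stabilizer of the code is an automorphism of our graph. The parity device behind this is that of Cai, F\"urer and Immerman \cite{CFI}. Exact local symmetries of two-body Hamiltonians without rotation invariance were used for a similar purpose in Refs.~\onlinecite{Kitaev06,Brell,CGY}. We also use second-order mediators \cite{KKR,OT}, four-spin singlet qubits as in Ref.~\onlinecite{CM}, and Yarotsky's expansion for relatively bounded perturbations \cite{Yarotsky}.

The paper is organized as follows. In Section~\ref{sec:main}, we state the result, introduce a reference model with multi-spin terms, and reduce the gap problem to a bound on the energy of one violated check. In Section~\ref{sec:matchings}, we show how decorated graphs reproduce multi-spin terms. The energy bound and the main result are proved in Section~\ref{sec:gap}. The appendix contains the cluster expansion.

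\section{Main result and proof strategy}\label{sec:main}

\subsection{The uniform gap for the decorated antiferromagnets}

A \emph{CSS code} consists of a finite set of qubits and a finite family $\cA$ of nonempty sets of qubits, called \emph{checks}. Each check is of type $X$ or $Z$, and checks of different types intersect in an even number of qubits. The \emph{stabilizer} of $a\in\cA$ is $\Sigma_a=\prod_{j\in a}X_j$ or $\Sigma_a=\prod_{j\in a}Z_j$, according to its type. The \emph{code space} $\cC$ is the subspace on which every $\Sigma_a$ equals one. A set of qubits is \emph{correctable} if every operator supported on it compresses to a scalar on $\cC$.

The code is \emph{$w$-limited} if each check contains at most $w$ qubits and each qubit lies in at most $w$ checks. Its \emph{Tanner graph} joins each check to its qubits. We fix an ordering of the qubits within each check, and write $j_a$ for the first qubit of $a$.

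Our graph $G$ is a \emph{decorated Tanner graph}. Each qubit is replaced by a copy of one finite graph, and each check $a$ by a finite graph depending only on $|a|$. We call these graphs \emph{cells}. The edges between the cells of $a$ and $j\in a$ depend only on the type and size of $a$ and on the position of $j$ in $a$.

\begin{thm}\label{thm:main}
For every $w\ge1$ there are a decoration rule and a constant $\gamma>0$ such that the following holds for the decorated Tanner graph $G$ of every $w$-limited CSS code.
\begin{enumerate}
\item The ground state space of $H_G$ has dimension $\dim\cC$ and consists of singlets. The rest of the spectrum lies at least $\gamma$ above the ground state energy.
\item Let $P$ be the ground state projection, and let $O$ act on the cells of a set $Y$ of Tanner vertices. If the qubits within distance $4$ of $Y$ form a correctable set, then $POP$ is a multiple of $P$.
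\item The Hilbert space of each qubit cell contains a subspace $\bC^2\otimes\cK_j$, whose first factor we identify with the qubit $j$, such that the ground state space is $U^*(\cC\otimes\Psi)$. Here $U$ is a product of two layers of commuting gates, each acting on one check cell and the adjacent qubit cells. The vector $\Psi$ is joined to a product state by a path of unique ground states of Hamiltonians whose range, local norm and inverse gap are bounded in terms of $w$.
\end{enumerate}
\end{thm}

Let us comment on this statement.
\begin{enumerate}
\item The degree of $G$ and the size of its cells are bounded in terms of $w$, but they are very large and we do not estimate them. We do not obtain planar graphs, and we prove nothing about the kagome lattice or any other standard lattice.
\item Frustration is needed for exact degeneracy: on a connected bipartite graph, the ground states of $H_G$ form a single spin multiplet \cite{LiebMattis}.
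\item For codes that are local on $\mathbb Z^d$, part 3 and the spectral flow \cite{BMNS} show that the ground state space is obtained from $\cC$, tensored with a product state, by a quasi-local unitary. Thus, $H_G$ is in the same phase as the code.
\item Haah's cubic code \cite{Haah} gives a three-dimensional Heisenberg antiferromagnet with fracton order. The codes of Ref.~\onlinecite{PK} give gapped antiferromagnets on graphs of bounded degree whose ground state spaces are quantum codes of constant rate and linear distance.
\end{enumerate}

The application to spin liquids is the following.

\begin{cor}\label{cor:toric}
There are a $\mathbb Z^2$-periodic, locally finite graph with finitely many vertices per unit cell and a constant $\gamma>0$ with the following properties. On each $L\times L$ torus with $L\ge20$, the antiferromagnet \eqref{eq:HG} has exactly four ground states and a gap of at least $\gamma$. The ground states are singlets, and $POP=\omega_L(O)P$ for every $O$ supported in a square of side $L/2$, where $\omega_L=\frac14\operatorname{Tr}(P\,\cdot)$. Every weak-$*$ limit $\omega$ of the $\omega_L$ is invariant under translations and spin rotations, and satisfies
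\[
\omega(O^*[H,O])\ge\gamma\big(\omega(O^*O)-|\omega(O)|^2\big)\qquad\text{for all local }O.
\]
In particular, its GNS Hamiltonian has a simple ground state and a gap of at least $\gamma$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to the toric code, with translation-invariant orderings. The symmetries of $\omega$ are inherited from $P$. For a normalized ground state $\psi$ of energy $E_0$, we have $\ip{O\psi}{(H_G-E_0)O\psi}\ge\gamma(\|O\psi\|^2-\|PO\psi\|^2)$, and $\|PO\psi\|=|\omega_L(O)|$ for large $L$. Now let $L\to\infty$.
\end{proof}

\subsection{The reference model}\label{sec:ref}

We first describe a spin-$1/2$ model with multi-spin terms, which the decorated graph will imitate. ``Real'' always refers to the standard product basis. A \emph{matching} $p$ is a set of disjoint pairs of spins, and as in Ref.~\onlinecite{LY} we set
\[
S_p=\prod_{(x,y)\in p}\bS_x\cdot\bS_y .
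\]

\subsubsection{The qubit block}

Take ten spins $d_0,d_1,d_2,d_3,x_0,x_1,z_0,z_1,o,o'$ and the permutations
\[
\xi=(d_0d_2)(z_0z_1),\qquad \zeta=(d_0d_1)(d_2d_3)(x_0x_1),\qquad c=(\xi\zeta)^2=(d_0d_2)(d_1d_3).
\]
They generate the dihedral group of order eight, in which $c$ is central. On the subspace $c=-1$, the real involutions $\xi$ and $\zeta$ anticommute. This subspace therefore factorizes, compatibly with its real structure, as $\bC^2\otimes\cK$ with $\xi=X\otimes1$ and $\zeta=Z\otimes1$. Spin rotations act on $\cK$ only.

The operator $\bS_o\cdot(\bS_{x_0}-\bS_{x_1})$ commutes with $\xi$ and anticommutes with $\zeta$, so on this subspace it equals $X\otimes O_X$. The real symmetric operator $O_X$ is nonzero on the singlets of $\cK$. Indeed, let $(o,x_0)$, $(o',x_1)$ and $(d_0,d_2)$ be singlets, and couple triplets on $(d_1,d_3)$ and $(z_0,z_1)$ to spin zero. This state has $c=-1$, and the expectation in it is $-3/4$. Likewise, $\bS_o\cdot(\bS_{z_0}-\bS_{z_1})=Z\otimes O_Z$ with $O_Z$ nonzero on singlets.

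Two nonzero quadratic forms are simultaneously nonzero somewhere. Choose a real unit singlet $\chi\in\cK$ in which both $O_X$ and $O_Z$ have nonzero expectation. Let $P_D$ project onto $\bC^2\otimes\chi$, and give the block the Hamiltonian $1-P_D$. For $u=0,1$,
\begin{equation}\label{eq:ports}
P_D\,\bS_o\cdot\bS_{x_u}P_D=\big(\mu_X+(-1)^u\nu_XX\big)P_D,\qquad
P_D\,\bS_o\cdot\bS_{z_u}P_D=\big(\mu_Z+(-1)^u\nu_ZZ\big)P_D .
\end{equation}
Exchanging the names of $x_0,x_1$ or of $z_0,z_1$ if necessary, we have $\nu_X,\nu_Z>0$.

\subsubsection{The mediator block}

A mediator of order $k$ has $2k$ spins $m_1,m_1',\dots,m_k,m_k'$, called \emph{ports}, and one partner spin for each port. Let $\phi$ be the product of the singlets joining the ports to their partners. Set
\[
\Omega_k=(1+S_p)^{1/2}\phi,\qquad p=\{(m_i,m_i'):1\le i\le k\}.
\]
Since $\|S_p\|<1$, this is a real unit singlet, and its reduced state on the ports is $2^{-2k}(1+S_p)$. Hence, a nonempty product of spin components on distinct ports has zero expectation unless it involves all $2k$ ports, in which case
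\begin{equation}\label{eq:mediator}
\Big\langle\Omega_k,\prod_{i=1}^kS^{\alpha_i}_{m_i}S^{\beta_i}_{m_i'}\,\Omega_k\Big\rangle=16^{-k}\prod_{i=1}^k\delta_{\alpha_i\beta_i}.
\end{equation}
The Hamiltonian of the block is $1-|\Omega_k\rangle\langle\Omega_k|$.

\subsubsection{The links}

The cell of a qubit $j$ is a qubit block, with Hamiltonian $h_j$. Let $\cE_a$ be the group of vectors of even weight in $\mathbb F_2^{\,a}$. The cell of a check $a$ contains one mediator of order $|a|$ for each $u\in\cE_a$, and $h_a$ is the sum of their Hamiltonians. Using the ordering of $a$, we label the ports of mediator $u$ as $m_{u,j},m'_{u,j}$ with $j\in a$. For a check of type $X$ and $\lambda>0$, set
\begin{equation}\label{eq:links}
v_a=\sum_{j\in a}v_{a,j},\qquad
v_{a,j}=-\lambda\sum_{u\in\cE_a}\Big(\bS_{m_{u,j}}\cdot\bS_{o^{(j)}}+\bS_{m'_{u,j}}\cdot\bS_{x^{(j)}_{u_j}}\Big),
\end{equation}
where the superscript indicates the qubit cell. For a check of type $Z$, replace $x$ by $z$. We call the individual terms \emph{links}, and those of the second kind \emph{marked links}. A check has at most $w2^w$ links. The reference Hamiltonian is
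\begin{equation}\label{eq:H}
H=\sum_jh_j+\sum_ah_a+\sum_av_a .
\end{equation}

\subsection{Reduction to a system with a product ground state}

The reference model and the decorated antiferromagnet share the following structure.

\begin{definition}\label{def:adm}
A Hamiltonian of the form \eqref{eq:H} on finite-dimensional cells is \emph{$\epsilon$-admissible} if $h_j,h_a\ge0$ have no eigenvalues in $(0,\frac12)$ and:
\begin{enumerate}
\item Each qubit cell carries a unitary representation $\xi_j,\zeta_j,c_j$ of the dihedral group that commutes with $h_j$. The kernel of $h_j$ is two-dimensional, and $c_j=-1$ on it.
\item Each check cell carries a unitary representation $R_a$ of $\cE_a$ that commutes with $h_a$. The kernel of $h_a$ is one-dimensional and is fixed by $R_a$.
\item We have $v_a=\sum_{j\in a}v_{a,j}$, where $v_{a,j}$ is self-adjoint and acts on the cells $a$ and $j$. For type $X$, it commutes with $c_j$, $\xi_j$, and $R_a(e)\zeta_j^{e_j}$ for all $e\in\cE_a$. For type $Z$, the roles of $\xi_j$ and $\zeta_j$ are exchanged.
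\item We have $\pm v_a\le\epsilon(1+h_a)$.
\end{enumerate}
\end{definition}

The reference model is $w2^w\lambda$-admissible, with $R_a(e)$ moving mediator $u$ to mediator $u+e$.

We will also need twisted and truncated models. Put $v_a^+=v_a$. Put $v_a^-=\zeta_{j_a}v_a\zeta_{j_a}$ for type $X$, and $v_a^-=\xi_{j_a}v_a\xi_{j_a}$ for type $Z$. In \eqref{eq:links}, this twist amounts to labeling the mediators by the vectors $u$ of odd weight. For $I\subseteq\cA$ and $s\in\{\pm1\}^{\cA}$, let
\[
H_I^s=\sum_jh_j+\sum_{a\in\cA}h_a+\sum_{a\in I}v_a^{s_a}.
\]
Let $\cH^-$ be the subspace on which all $c_j=-1$. As before, it factorizes into the qubits, spaces $\cK_j$, and the check cells. Here $h_j=1\otimes h_j'$, where $h_j'$ has a one-dimensional kernel. Finally, let $\cC_t$ be the subspace of the qubits on which $\Sigma_a=t_a$ for all $a$.

\begin{lemma}\label{lem:reduction}
Let $H$ be $\epsilon$-admissible.
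\begin{enumerate}
\item If $\epsilon\le1/(8w)$, then $H\ge\min\operatorname{spec}H+\frac14$ on the orthogonal complement of $\cH^-$.
\item There is a unitary $U$ on $\cH^-$, of the form described in Theorem~\ref{thm:main}, such that
\begin{equation}\label{eq:sectors}
UH_I^sU^*=\bigoplus_t1_{\cC_t}\otimes\tilde H_I(st),\qquad
\tilde H_I(s)=\sum_jh_j'+\sum_{a\in\cA}h_a+\sum_{a\in I}\tilde v_a(s_a).
\end{equation}
The term $\tilde v_a(\pm1)$ acts within Tanner distance $2$ of $a$, and is bounded above and below by $\epsilon(1+h_a)$ and $-\epsilon(1+h_a)$. The unitary $U$ is a polynomial in the $\xi_j,\zeta_j,R_a(e)$ that depends only on the code. It acts trivially when all check cells are in their ground states.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $c_j$ commutes with $H$. Consider the sector in which $c_j=+1$ exactly for $j\in B\ne\emptyset$. Let $H'$ be obtained by deleting the cells of $B$ and of the at most $w|B|$ checks meeting $B$, together with all terms acting on them. In this sector $h_j\ge\frac12$ for $j\in B$, and always $h_a+v_a\ge-\epsilon$. Thus,
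\[
H\ge\min\operatorname{spec}H'+(\tfrac12-\epsilon w)|B| .
\]
A ground state of $H'$, tensored with ground states of the deleted cells, shows that $\min\operatorname{spec}H\le\min\operatorname{spec}H'+\epsilon w|B|$. This proves the first claim.

For the second, let $a$ be of type $X$. By Definition~\ref{def:adm}, on $\cH^-$ we have
\[
v_{a,j}=A^+_{a,j}+X_jA^-_{a,j},
\]
where $A^\pm_{a,j}$ act on $\cK_j$ and the cell $a$. The operator $A^+_{a,j}$ commutes with $R_a$, and $R_a(e)A^-_{a,j}=(-1)^{e_j}A^-_{a,j}R_a(e)$. For $j\in a\setminus\{j_a\}$, define the commuting projections $n_{a,j}=\frac12\big(1-R_a(\{j,j_a\})\big)$, identifying sets with their indicator vectors. Let
\[
U_a=\prod_{j\in a\setminus\{j_a\}}\big(1-n_{a,j}+n_{a,j}X_j\big).
\]
For $j\ne j_a$, the operator $A^-_{a,j}$ flips $n_{a,j}$ and no other of these projections, whereas $A^-_{a,j_a}$ flips all of them. Therefore,
\[
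U_a\,X_jA^-_{a,j}\,U_a^*=\begin{cases}A^-_{a,j}&j\ne j_a,\\ \Sigma_aA^-_{a,j_a}&j=j_a.\end{cases}
\]
Define $U_b$ in the same way for checks $b$ of type $Z$. Let $U_X$ and $U_Z$ be the products of the gates of each type, and set $U=U_ZU_X$.

Conjugation by $U_X$ acts on the terms of type $X$ as just computed. It multiplies $Z_jA^-_{b,j}$ by signs $(-1)^{n_{a,j}}$ with $a\ni j$. Conjugation by $U_Z$ then replaces this $Z_j$ by $1$ or $\Sigma_b$. It also multiplies each $\Sigma_a$ of type $X$ by signs $(-1)^{n_{b,j}}$ with $j\in a\cap b$. After both steps, the qubits enter $Uv_aU^*$ only through the factor $\Sigma_a$ in front of $A^-_{a,j_a}$, and twisting reverses the sign of the same term. Since $U$ commutes with all $h_j$ and $h_a$, this proves \eqref{eq:sectors}. The bound on $\tilde v_a(\pm1)$ follows by restricting that on $Uv_a^\pm U^*$ to the code space.
\end{proof}

One finds $U^*\Sigma_aU=\prod_{j\in a}\xi_j\prod_bR_b(a\cap b)$ for $a$ of type $X$, with $b$ running over the checks of type $Z$, and similarly for the other type. These are the graph automorphisms mentioned in the introduction.

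Each $\tilde H_I(s)$ is a perturbation of a Hamiltonian with a product ground state. For the decorated graph, the perturbation is small only relative to $h_a$, and not in norm. We therefore need the following variant of Ref.~\onlinecite{Yarotsky}, which is proved in the appendix.

\begin{prop}\label{prop:cluster}
For every $m\geq1$ there are $\epsilon_0,\gamma_0>0$ with the following property. Consider finitely many sites with finite-dimensional Hilbert spaces and on-site terms $h_x\ge0$, each with a one-dimensional kernel and a gap of at least $\frac12$. Let $v_a$ be self-adjoint operators supported on nonempty sets $\Lambda_a$. Assume that $|\Lambda_a|\le m$, that each site lies in at most $m$ of these sets, and that
\[
\pm v_a\le\epsilon_0\Big(1+\sum_{x\in\Lambda_a}h_x\Big).
\]
For $\theta\in[-1,1]$, let $E_I(\theta)$ be the lowest eigenvalue of $\sum_xh_x+\theta\sum_{a\in I}v_a$. Then:
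\begin{enumerate}
\item This eigenvalue is simple, and the gap above it is at least $\gamma_0$.
\item For $a\in I$, the difference $D_{a,I}=E_I-E_{I\setminus\{a\}}$ extends to a holomorphic function of $|\theta|<1$ that is bounded by $1$.
\item Call two indices adjacent if their supports intersect. If $I\subseteq I'$ and $I$ contains all indices within $r$ steps of $a$, then $|D_{a,I}-D_{a,I'}|\le e^{-r}$.
\end{enumerate}
\end{prop}

From now on, $\epsilon_0$ and $\gamma_0$ are the constants for $m=1+w+w^2$, so that the proposition applies to $\tilde H_I(s)$ whenever $\epsilon\le\epsilon_0$. Write $E_I(s)$ for the lowest eigenvalue of $\tilde H_I(s)$. The cost of violating the check $a\in I$ is
\[
\Delta_{a,I}(s)=E_I(s)\big|_{s_a=-1}-E_I(s)\big|_{s_a=+1}.
\]
By \eqref{eq:sectors}, Theorem~\ref{thm:main} will follow once we realize $H_G$, up to scale and a constant, as an admissible model with small $\epsilon$ for which
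\begin{equation}\label{eq:goal}
\Delta_{a,\cA}(s)\ge\gamma_1>0
\end{equation}
uniformly in $a$, $s$ and the code. By part 3 of the proposition, this only needs to be checked on systems of bounded size.

\section{Matching operators from decorated edges}\label{sec:matchings}

In this section all systems are finite. We show that a rescaled antiferromagnet can approximate any real, rotation-invariant Hamiltonian while preserving its permutation symmetries.

\subsection{Basic notions of approximation}

Given isometries $W_k$, we write $H_k\to H$ if
\[
\|e^{-H_k}-W_ke^{-H}W_k^*\|\longrightarrow0 .
\]
By continuous functional calculus, this is equivalent to the following: for one, and hence every, real $z<\min\operatorname{spec}H$, eventually $H_k>z$, and $\|(H_k-z)^{-1}-W_k(H-z)^{-1}W_k^*\|\to0$. We use four elementary facts.
\begin{itemize}
\item[(F1)] Approximations can be composed, by the triangle inequality. Approximations on different tensor factors can be added.
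\item[(F2)] If $W_k\psi=\psi\otimes\Omega_k$ and $B$ is a fixed self-adjoint operator on the original space, then $H_k+B\otimes1\to H+B$. This follows from the Neumann series at a sufficiently negative $z$.
\item[(F3)] Suppose that projections $\Pi_k$ and $\Pi\neq0$ commute with $H_k$ and $H$, and that $\Pi_kW_k=W_k\Pi$. Then the lowest eigenvalue of $H_k$ on $\operatorname{ran}\Pi_k$ converges to that of $H$ on $\operatorname{ran}\Pi$.
\item[(F4)] Suppose that $W_k$ intertwines symmetries of $H$ and $H_k$, and that the ground state space of $H$ is irreducible under them. Then, for large $k$, the ground state space of $H_k$ carries an equivalent representation, and the lower limit of the gaps is at least the gap of $H$. Indeed, the corresponding spectral projections converge in norm, and Schur's lemma excludes a splitting.
\end{itemize}

All of our approximations come from the next lemma. We suppress the index $k$, and write $P=WW^*$ and $Q=1-P$.

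\begin{lemma}\label{lem:second}
Let $K\ge0$ have kernel $\operatorname{ran}W$, and suppose that its lowest nonzero eigenvalue tends to infinity. Let negative powers of $K$ vanish on the kernel. If $V$ is self-adjoint and
\[
\|K^{-1/2}VK^{-1/2}\|\to0,\qquad \|K^{-1/2}VP\|=O(1),\qquad W^*(V-VK^{-1}V)W\to H,
\]
then $K+V\to H$.
\end{lemma}

\begin{proof}
Fix $z<\min\operatorname{spec}H$. On $\operatorname{ran}Q$, we have $Q(K+V-z)Q=K^{1/2}(1+o(1))K^{1/2}$. This operator is eventually positive, and its inverse $R$ satisfies $\|R\|\to0$ and $\|RQVP\|\to0$. The Schur complement $W^*(V-z-VRV)W$ converges to $H-z>0$. Hence, $K+V-z$ is eventually positive, and the block inversion formula gives the convergence of resolvents.
\end{proof}

\subsection{A recursion over matchings}

A real, self-adjoint, rotation-invariant operator $B$ is a real linear combination of the operators $S_p$. To see this, expand $B$ in products of spin components on distinct sites. It commutes with time reversal, so only products of even length occur. The coefficients are invariant tensors of even rank, and these are spanned by products of Kronecker deltas \cite{Weyl}. We say that $B$ has \emph{degree} at most $r$ if only matchings with at most $r$ pairs are needed. With $S_{xy}=\bS_x\cdot\bS_y$, we have
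\begin{equation}\label{eq:contract}
S_{xy}^2=\tfrac3{16}-\tfrac12S_{xy},\qquad S_{xy}S_{yz}+S_{yz}S_{xy}=\tfrac12S_{xz}
\end{equation}
for distinct $x,y,z$.

\begin{prop}\label{prop:matchings}
Let a finite group $\Gamma$ permute a finite set of spins. Let $B$ be real, self-adjoint, and invariant under $\Gamma$ and spin rotations. Then there are $\Gamma$-invariant operators $B_k$ of degree at most one, on larger $\Gamma$-sets of spins, with $B_k\to B$. The isometries have the form $W_k\psi=\psi\otimes\Omega_k$ with $\Omega_k$ a $\Gamma$-invariant singlet.
\end{prop}

\begin{proof}
By (F1), it suffices to lower the degree $r\ge2$ by one. In each case, we write $B=B'-\sum_\tau Q_\tau$ with $B'$ of lower degree, and attach separate new spins to each term $Q_\tau$. Replacing each $Q_\tau$ by the $|\Gamma|$ translates of $Q_\tau/|\Gamma|$, we may assume that $\Gamma$ permutes the indices $\tau$ freely, together with the data defining the terms. It then permutes the sets of new spins as labeled copies, which gives the asserted invariance. Different indices $\tau$ produce no cross terms in Lemma~\ref{lem:second}, because their new spins are disjoint.

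Suppose that $r\ge3$. Split a matching with $r$ pairs as $p=p'\cup p''\cup\{(x,y)\}$ with $p',p''$ nonempty. For real $f,f'$, let
\[
\mathbf F=f\,\bS_xS_{p'}+f'\,\bS_yS_{p''}.
\]
By \eqref{eq:contract}, $\mathbf F^2$ equals $2ff'S_p$ up to terms of lower degree. So we can take $Q_\tau=\frac14\mathbf F_\tau^2$. Attach two spins $m,m'$ to each $\tau$, and set
\[
K=t^2\sum_\tau\big(S_{mm'}+\tfrac34\big),\qquad V=B'+t\sum_\tau\bS_m\cdot\mathbf F_\tau .
\]
Both operators have degree less than $r$. As $t\to\infty$, Lemma~\ref{lem:second} gives $K+V\to B'-\frac14\sum_\tau\mathbf F_\tau^2=B$.

Suppose now that $r=2$. For four distinct spins, let $\mathbf F=f_1\bS_1+f_3\bS_3$ and $\mathbf G=f_2\bS_2+f_4\bS_4$ with real coefficients. By \eqref{eq:contract}, up to terms of degree at most one,
\[
(\mathbf F\cdot\mathbf G)^2=2f_1f_2f_3f_4\,(S_{12}S_{34}+S_{14}S_{23}).
\]
Both signs are available, and the three sums of this form span the three perfect matchings of the four spins. So we can take $Q_\tau=\frac3{16}(\mathbf F_\tau\cdot\mathbf G_\tau)^2$.

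Attach four spins $m_1,\dots,m_4$ to each $\tau$, at first restricted to their two-dimensional singlet space. Consider
\[
B_t=B'+t^2\sum_\tau\big(S_{m_1m_3}+\tfrac34\big)+t\sum_\tau(\mathbf F_\tau\cdot\mathbf G_\tau)\,S_{m_1m_2}.
\]
When $(m_1,m_3)$ is a singlet, $S_{m_1m_2}$ has mean $0$ and second moment $\frac3{16}$. Lemma~\ref{lem:second} therefore gives $B_t\to B$ as $t\to\infty$.

To obtain $B_t$ for fixed $t$, lift the restriction and take $K=\frac{\rho^2}2\sum_\tau(\bS_{m_1}+\dots+\bS_{m_4})^2$ and
\[
V=B'+\sum_\tau\Big[t^2\big(S_{m_1m_3}+\tfrac34\big)+\tfrac{3t}8(\mathbf F_\tau^2+\mathbf G_\tau^2)+\rho\sqrt{\tfrac{3t}2}\,\big(\mathbf F_\tau\cdot\bS_{m_1}-\mathbf G_\tau\cdot\bS_{m_2}\big)\Big].
\]
These have degree at most one. The last term maps the singlet space to total spin one, where the energy is $\rho^2$. Compressed to the singlet space, $S^\alpha_{m_1}S^\beta_{m_1}$ and $S^\alpha_{m_2}S^\beta_{m_2}$ equal $\frac14\delta_{\alpha\beta}$, and $S^\alpha_{m_1}S^\beta_{m_2}$ equals $\frac13\delta_{\alpha\beta}S_{m_1m_2}$. The second-order contribution of $\tau$ is thus
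\[
-\tfrac{3t}2\Big[\tfrac14(\mathbf F_\tau^2+\mathbf G_\tau^2)-\tfrac23(\mathbf F_\tau\cdot\mathbf G_\tau)S_{m_1m_2}\Big],
\]
and $K+V\to B_t$ as $\rho\to\infty$.
\end{proof}

\subsection{The decorated edge}

It remains to remove the coupling constants. Let $n\ge2$, and let $A,B$ be the two parts of $K_{n,n}$, with total spins $\bS_A,\bS_B$. Put $\bS=\bS_A+\bS_B$. Shifted to have ground state energy zero, the antiferromagnet $\bS_A\cdot\bS_B$ on this graph is \cite{LiebMattis}
\begin{equation}\label{eq:casimir}
h^{(n)}=\tfrac12\bS^2+\tfrac12\big[\tfrac n2(\tfrac n2+1)-\bS_A^2\big]+\tfrac12\big[\tfrac n2(\tfrac n2+1)-\bS_B^2\big].
\end{equation}
It has a unique singlet ground state $\Omega^{(n)}$ and a gap of $1$.

Fix vertices $i\in A$ and $i'\in B$, and set $\mathbf T=\bS_i+\bS_{i'}$. To \emph{decorate} a pair of spins $y,y'$ is to add a new copy of $K_{n,n}$ and to join each of $y,y'$ to both $i$ and $i'$. The four joining edges contribute
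\[
v^{(n)}=(\bS_y+\bS_{y'})\cdot\mathbf T .
\]
This term has norm of order one. It is nevertheless weak, because the Néel order of $K_{n,n}$ cancels in $\mathbf T$.

\begin{lemma}\label{lem:edge}
Write $h=h^{(n)}$. The vectors $T^\alpha\Omega^{(n)}$ are eigenvectors of $h$ with eigenvalue $\frac n2+1$, and
\[
\ip{T^\alpha\Omega^{(n)}}{T^\beta\Omega^{(n)}}=\tfrac13\big(1-\tfrac1n\big)\delta_{\alpha\beta}.
\]
Moreover, for all vectors $\phi,\psi$,
\begin{equation}\label{eq:form}
|\ip\phi{v^{(n)}\psi}|\le9n^{-1/2}\big(\|h^{1/2}\phi\|\,\|\psi\|+\|\phi\|\,\|h^{1/2}\psi\|\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi$ project onto the product of the symmetric subspaces of $A$ and $B$. By \eqref{eq:casimir}, $h=\frac12\bS^2$ on $\operatorname{ran}\Pi$, and $h\ge\frac n2$ on its complement. Permutation symmetry gives $\Pi\mathbf T\Pi=\frac1n\bS\,\Pi$.

In particular, $\Pi T^\alpha\Omega^{(n)}=0$. So $T^\alpha\Omega^{(n)}$ is a sum of two vectors of total spin one, in each of which one part has spin $\frac n2-1$ and the other has spin $\frac n2$. Both have energy $\frac n2+1$. In the ground state,
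\[
\langle\bS_i\cdot\bS_{i'}\rangle=n^{-2}\langle\bS_A\cdot\bS_B\rangle=-\tfrac14-\tfrac1{2n},
\]
so that $\langle\mathbf T^2\rangle=1-\frac1n$. Rotation invariance gives the stated inner products.

Finally, split $T^\alpha=(1-\Pi)T^\alpha+\Pi T^\alpha(1-\Pi)+\frac1nS^\alpha\Pi$. We have
\[
\|T^\alpha\|=1,\qquad\|(1-\Pi)\psi\|\le\sqrt{2/n}\,\|h^{1/2}\psi\|,\qquad\|S^\alpha\Pi\psi\|\le\sqrt2\,\|h^{1/2}\psi\| .
\]
This bounds $|\ip\phi{T^\alpha\psi}|$ by one third of the right side of \eqref{eq:form}. The operators $S_y^\alpha+S_{y'}^\alpha$ have norm one and commute with $h$, so summing over $\alpha$ completes the proof.
\end{proof}

A decoration by itself is ferromagnetic. To obtain both signs, we replace every spin by a path with three vertices. The antiferromagnet on this path has a gap of $1$ above a spin-$1/2$ doublet. On the doublet, each end spin acts as $\frac23$ times the total spin, and the middle spin as $-\frac13$ times the total spin.

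Let $B=\sum_\ell J_\ell\,\bS_{x_\ell}\cdot\bS_{y_\ell}$ be given by a finite list of terms, with $J_\ell\ne0$ and repetitions allowed. For large $\kappa$, define a simple graph $G_\kappa(B)$ as follows. Replace each spin by a path with a distinguished end. For each term $\ell$:
\begin{itemize}
\item if $J_\ell<0$, decorate the distinguished ends of $x_\ell$ and $y_\ell$, with $n_\ell=\lceil16\kappa/(27|J_\ell|)\rceil$;
\item if $J_\ell>0$, decorate the distinguished end of $x_\ell$ and the middle of $y_\ell$, with $n_\ell=\lceil8\kappa/(27J_\ell)\rceil$.
\end{itemize}
Let $W$ map each spin equivariantly onto the doublet of its path, and place each decoration in its ground state.

\begin{prop}\label{prop:unit}
As $\kappa\to\infty$, we have $\kappa H_{G_\kappa(B)}+C_\kappa\to B$. The constants $C_\kappa$ depend only on the number of spins and on the numbers $J_\ell$. Every symmetry of the list acts by an automorphism of $G_\kappa(B)$, and $W$ intertwines the two actions.
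\end{prop}

\begin{proof}
Let $K$ be $\kappa$ times the sum of the Hamiltonians of the paths and decorations, each shifted to have ground state energy zero. Its gap is $\kappa$. Let $V=\kappa\sum_\ell v^{(n_\ell)}$. Each $\kappa/n_\ell$ converges, so \eqref{eq:form} gives
\[
\|K^{-1/2}VK^{-1/2}\|=O(\kappa^{-1/2}),\qquad\|K^{-1/2}VP\|=O(1),\qquad PVP=0 .
\]
Applied to $\operatorname{ran}P$, the term $\ell$ excites its own decoration to energy $n_\ell/2+1$, and at most two paths to an energy of order one. Different terms excite different decorations. By Lemma~\ref{lem:edge},
\[
-W^*VK^{-1}VW=-\sum_\ell\frac{2\kappa}{3n_\ell}\Big(\tfrac32+2g_\ell\,\bS_{x_\ell}\cdot\bS_{y_\ell}\Big)+o(1),
\]
where $g_\ell=\frac49$ if $J_\ell<0$ and $g_\ell=-\frac29$ if $J_\ell>0$. Up to a constant, this converges to $B$, and Lemma~\ref{lem:second} applies. Symmetries of the list permute the paths and decorations as labeled copies.
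\end{proof}

\section{The uniform spectral gap}\label{sec:gap}

We first prove \eqref{eq:goal} for the reference model, and then transfer it to the decorated graph.

\subsection{Bounding the cost of a violated check}

\begin{lemma}\label{lem:cost}
There are $\lambda_1,c_1>0$, depending only on $w$, such that the reference model of every $w$-limited code satisfies $\Delta_{a,\cA}(s)\ge c_1\lambda^{2w}$ for all $a$, all $s$ and all $0<\lambda\le\lambda_1$.
\end{lemma}

\begin{proof}
The energy $E_{\cA\setminus\{a\}}(s)$ does not depend on $s_a$. By Proposition~\ref{prop:cluster}, $\Delta_{a,\cA}(s)$ therefore extends to a holomorphic function of $|\lambda|<\epsilon_0/(w2^w)$ that is bounded by $2$. Let $k=|a|$. By Cauchy's estimates, it suffices to show that its Taylor series starts with a positive multiple of $\lambda^{2k}$, with a coefficient depending only on $k$ and the type of $a$. We may compute this series on a fixed code. We take $a$ to be of type $X$, the other case being identical.

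Write the two models with $s_a=\pm1$ as $H_0-\lambda V^\pm$, and let $E^\pm$ be the corresponding values of $E_\cA(s)$. Let $\psi$ be a normalized ground state of $H_0$ whose qubits are in the code space. Then $U\psi=\psi$. By \eqref{eq:sectors}, for small $\lambda$, the function
\[
\mathcal G^\pm(z)=\ip\psi{(H_0-\lambda V^\pm-z)^{-1}\psi}
\]
has $E^\pm$ as its only pole in $|z|\le\frac12$. Hence,
\begin{equation}\label{eq:contour}
E^\pm=\oint z\,\mathcal G^\pm(z)\,dz\Big/\oint \mathcal G^\pm(z)\,dz,
\end{equation}
with integrals over $|z|=\frac12$.

Let $R=(H_0-z)^{-1}$. For $l\geq 1$, the coefficient of $\lambda^l$ in $\mathcal G^\pm$ is $z^{-2}\ip\psi{V^\pm RV^\pm\cdots RV^\pm\psi}$, with $l$ factors $V^\pm$. Expand it into \emph{words}, that is, sequences of $l$ links. The Hamiltonian of each block is a projection, so each $R$ is a sum over the possible sets of excited blocks. Once these sets and the spin components are specified, a word factorizes. It gives a number for each mediator and a $2\times2$ matrix for each qubit block. We use three observations.
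\begin{itemize}
\item[(a)] A qubit block that is hit exactly once gives zero, because $P_DS^\alpha_yP_D=0$.
\item[(b)] A qubit block that is hit exactly twice, both times at the same spin $y$, gives a multiple of the identity that does not depend on $y$. This holds because $P_DS^\alpha_yS^\beta_yP_D=\frac14\delta_{\alpha\beta}P_D$.
\item[(c)] Consider a mediator that is hit, but at most once at each port. It gives zero unless all its ports are hit and it remains excited from the first hit to the last. In that case, it gives \eqref{eq:mediator}. This follows by expanding each projection $1-|\Omega_k\rangle\langle\Omega_k|$.
\end{itemize}

Let $l\le2k$. Call $j\in a$ \emph{inert} for a word if no marked link between $a$ and $j$ occurs in it, or if the block $j$ is hit exactly twice, by one and the same link. Recall that the mediators of $a$ are labeled by even vectors in $V^+$ and by odd vectors in $V^-$. For a word with an inert qubit, let $j$ be the first one, and flip the coordinate $u_j$ in the labels of all mediators of $a$. This only exchanges $x_0^{(j)}$ and $x_1^{(j)}$ in the marked links between $a$ and $j$. It preserves the set of inert qubits and, by (b), the value of the word. Words with an inert qubit therefore cancel in $\mathcal G^+-\mathcal G^-$.

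Now consider a nonzero word without an inert qubit. Every $j\in a$ is hit by a marked link of $a$, and by (a) it is hit at least twice. Each link hits exactly one qubit block. So $l=2k$, and every $j\in a$ is hit exactly twice, by distinct links. In particular, no link is repeated. By (c), the word consists of the $2k$ links of a single mediator $u$ of $a$, in some order.

For a given order, let $N_1,\dots,N_{2k-1}\ge1$ be the numbers of excited blocks in the intermediate states. They do not depend on $u$. By \eqref{eq:ports} and \eqref{eq:mediator}, the value of the word is
\[
16^{-k}\prod_{i=1}^{2k-1}(N_i-z)^{-1}\,\Big\langle\psi,\prod_{j\in a}\big(\mu_X+(-1)^{u_j}\nu_XX_j\big)\psi\Big\rangle .
\]
Summing the last product over even $u$ and subtracting the sum over odd $u$ gives $(2\nu_X)^k\Sigma_a$, and $\Sigma_a\psi=\psi$. Thus,
\[
\mathcal G^+-\mathcal G^-=\lambda^{2k}z^{-2}g(z)+O(\lambda^{2k+1}),\qquad
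g(z)=\Big(\frac{\nu_X}8\Big)^k\sum_{\text{orders}}\ \prod_{i=1}^{2k-1}(N_i-z)^{-1}.
\]
At $\lambda=0$ we have $\mathcal G^\pm=-1/z$. Inserting this into \eqref{eq:contour} yields $E^--E^+=g(0)\lambda^{2k}+O(\lambda^{2k+1})$, and $g(0)>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose the parameters in order. First, fix $\lambda\le\min\{\lambda_1,1\}$ so small that
\[
\epsilon:=9w2^w\sqrt{2\lambda}\le\min\{\epsilon_0,1/(8w)\}.
\]
Set $\gamma_1=c_1\lambda^{2w}/3$, and fix $r$ with $4e^{-r}\le\gamma_1$.

\emph{The graph.} Apply Proposition~\ref{prop:matchings} to the qubit block, with the dihedral group, and to the mediators of orders $1,\dots,w$, with the trivial group. This gives blocks with two-body exchange interactions, to an accuracy that we fix below. Write the interaction of the qubit block as a list of terms on which the dihedral group acts freely, by averaging. Together with the links \eqref{eq:links}, these blocks form a two-body Hamiltonian $B$ for each code. We drop its additive constant and set $G=G_\kappa(B)$. The decorations of the links of $a$ are assigned to the cell of $a$. This defines a decoration rule.

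\emph{Admissibility.} Up to a constant, $\kappa H_G$ has the form \eqref{eq:H}. Here $h_j$ is $\kappa$ times the antiferromagnet on the qubit cell, shifted to have ground state energy zero. The term $h_a$ is the sum of the corresponding operators for the mediators of $a$ and of the operators $\kappa h^{(n)}$ for its links. Finally, $v_{a,j}$ is the sum of the operators $\kappa v^{(n)}$ over the links between $a$ and $j$.

The operators $\xi_j,\zeta_j,R_a(e)$ permute paths and decorations, and part 3 of Definition~\ref{def:adm} is inherited from \eqref{eq:links}. Suppose that the two-body blocks are sufficiently accurate and that $\kappa$ is sufficiently large. Then Proposition~\ref{prop:unit} and (F4) give part 1, unique singlet ground states for the mediators, and the gaps of $\frac12$. The representation $R_a$ permutes identical copies, so it fixes their product ground state. This is part 2. For the links, $\kappa/n\le2\lambda$, and \eqref{eq:form} gives
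\[
\pm\kappa v^{(n)}\le9\sqrt{2\lambda}\,\big(1+\kappa h^{(n)}\big).
\]
Summing over at most $w2^w$ links shows that the model is $\epsilon$-admissible.

\emph{The cost of a violated check.} We use the superscripts ``ref'' and $G$ to distinguish the two models. Given $a$, let $I$ be the set of checks within $r$ steps of $a$, in the sense of Proposition~\ref{prop:cluster}. For both models, that proposition gives
\begin{equation}\label{eq:truncate}
|\Delta_{a,\cA}(s)-\Delta_{a,I}(s)|\le2e^{-r}.
\end{equation}
Apart from decoupled cells, $\tilde H_I(s)$ is the operator associated with the subcode formed by the checks within Tanner distance $2$ of $I$ and their qubits. Up to isomorphism, only finitely many such subcodes, orderings, subsets $I$ and signs $s$ occur.

Fix one of these cases. By \eqref{eq:sectors}, $E_I(s)$ is the lowest eigenvalue of $H_I^s$ on the range of a projection that is a polynomial in the $\xi_j,\zeta_j,R_b(e)$. Our isometries intertwine these operators. By (F1) and (F2), the two-body version of $H_I^s$ converges to the reference version as the blocks become more accurate. By Proposition~\ref{prop:unit}, the decorated version converges to the two-body version as $\kappa\to\infty$, up to constants independent of $s$. Decorations of links outside $I$ are decoupled and play no role.

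We can therefore fix first the two-body blocks and then $\kappa$ so that the model is admissible and, by (F3),
\[
|\Delta^G_{a,I}(s)-\Delta^{\rm ref}_{a,I}(s)|\le\gamma_1
\]
in all of the finitely many cases. These choices depend only on $w$. Lemma~\ref{lem:cost} and \eqref{eq:truncate} now give
\[
\Delta^G_{a,\cA}(s)\ge3\gamma_1-4e^{-r}-\gamma_1\ge\gamma_1 ,
\]
which is \eqref{eq:goal}.

\emph{Conclusion.} Changing one sign at a time, we find $E_\cA(t)\ge E_\cA(+)+\gamma_1$ for every $t$ other than the constant sign $+$. Let $\Psi$ be the unique ground state of $\tilde H_\cA(+)$. By Lemma~\ref{lem:reduction} and Proposition~\ref{prop:cluster}, the ground state space of $H_G$ is $U^*(\cC\otimes\Psi)$, and its gap is at least
\[
\gamma=\kappa^{-1}\min\{\gamma_0,\gamma_1,\tfrac14\}.
\]
Spin rotations commute with $U$ and act trivially on the qubits. Since $\Psi$ is nondegenerate, all ground states are singlets. The path in part 3 is obtained by letting $\theta$ run from $0$ to $1$ in Proposition~\ref{prop:cluster}.

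For part 2, compress $O$ to $\cH^-$, which does not enlarge its support. Each of the two layers of $U$ enlarges the support by at most $2$ in the Tanner graph. The partial expectation of $UOU^*$ in $\Psi$ is thus an operator on the qubits within distance $4$ of $Y$. If these form a correctable set, it compresses to a scalar on $\cC$. This completes the proof.
\end{proof}

\appendix

\section{Cluster expansion for relatively bounded perturbations}

We prove Proposition~\ref{prop:cluster}. The method is that of Ref.~\onlinecite{Yarotsky}. We give the argument because we need it without translation invariance, and with control on energy differences. Let $|\theta|\le1$ be complex, and put $H=\sum_xh_x+\theta\sum_{a\in I}v_a$.

\subsection{The polymer representation}

Fix $t\ge1$. For $J\subseteq I$, let $\Lambda_J=\bigcup_{a\in J}\Lambda_a$ and
\[
F_J(\mathbf z)=\exp\Big[-t\Big(\sum_{x\in\Lambda_J}h_x+\theta\sum_{a\in J}z_av_a\Big)\Big],\qquad
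T_J=\sum_{\mathbf z\in\{0,1\}^J}(-1)^{|J|-\sum_az_a}F_J(\mathbf z).
\]
The operator $T_J$ factorizes over the connected components of $J$. By inclusion-exclusion,
\[
e^{-tH}=\sum_{J\subseteq I}T_J\otimes\bigotimes_{x\notin\Lambda_J}e^{-th_x}.
\]
Let $\rho=1/(m\epsilon_0)>1$. For $|z_a|\le\rho$, the relative bound shows that the Hermitian part of the operator in parentheses is at least $-|J|$. Hence, $\|F_J(\mathbf z)\|\le e^{t|J|}$. Integrating against $\prod_a dz_a/(2\pi i\,z_a(z_a-1))$ over $|z_a|=\rho$ reproduces $T_J$, so
\[
\|T_J\|\le\big(e^t/(\rho-1)\big)^{|J|}.
\]
Next, write $e^{-th_x}=p_x+q_x$, where $p_x$ is the rank-one ground state projection and $\|q_x\|\le e^{-t/2}$. Given $\delta>0$, choose first $t$ and then $\epsilon_0$ so that $e^{-t/2}\le\delta$ and $e^t/(\rho-1)\le\delta$.

Insert these expansions into $Z_N=\operatorname{Tr}e^{-NtH}$. A term of the resulting sum is a set of \emph{events} at times in $\mathbb Z/N\mathbb Z$. An event is either an index $a\in J$, with support $\Lambda_a$, or a factor $q_x$, with support $\{x\}$. Two events are adjacent if their supports intersect and their times differ by at most one. The degree of this graph is bounded in terms of $m$.

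A \emph{polymer} $\pi$ is a connected set of events that occurs in the expansion. Its weight $\mathrm w(\pi)$ is the value of the term consisting of $\pi$ alone. On each site, events from different components are separated in time by a rank-one factor $p_x$. The value of a term is therefore the product of the weights of its components. Thus, $Z_N$ is the partition function of a polymer gas, in which two polymers are incompatible if they contain equal or adjacent events.

If $|\pi|<N$, then some time slice carries the rank-one projection $\bigotimes_xp_x$, and $|\mathrm w(\pi)|\le\delta^{|\pi|}$. Otherwise, $|\mathrm w(\pi)|\le\delta^{|\pi|}\dim\cH$, where $\cH$ is the full Hilbert space. In either case, $|\mathrm w(\pi)|\le(2\delta)^{|\pi|}$ once $2^N\ge\dim\cH$.

\subsection{Convergence and its consequences}

The number of connected sets of size $l$ through a given event grows at most exponentially in $l$. So there is a $\delta$, depending only on $m$, for which
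\[
\sum_{\pi'\text{ incompatible with }\pi}|\mathrm w(\pi')|\,e^{2|\pi'|}\le|\pi|\qquad\text{for all }\pi .
\]
Under this condition, the theorem of Koteck\'y and Preiss \cite{KP} states that $Z_N=\exp\sum_C\Phi(C)$. The sum runs over clusters, that is, sets of polymers that are connected under incompatibility. The value $\Phi(C)$ is a holomorphic function of the weights of the polymers in $C$. Moreover, for each event $\eta$,
\begin{equation}\label{eq:KP}
\sum_{C\text{ containing }\eta}|\Phi(C)|\,e^{\|C\|}\le1,\qquad\|C\|=\sum_{\pi\in C}|\pi| .
\end{equation}

Clusters with $\|C\|<N/2$ lift to the time axis $\mathbb Z$, and their weights do not depend on $N$. Define
\[
\mathcal F_I(\theta)=-\frac1t\sum_C\Phi(C),
\]
where the sum is over clusters on $\mathbb Z$ modulo time translations. By \eqref{eq:KP}, it converges uniformly for $|\theta|\le1$, and
\[
\sum_k e^{-Nt(E_k-\mathcal F_I)}=1+O\big(Ne^{-N/2}\big)\qquad\text{as }N\to\infty,
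\]
where the $E_k$ are the eigenvalues of $H$. The implied constant may depend on the volume, which is fixed here. For real $\theta$, it follows that $\mathcal F_I(\theta)$ is the lowest eigenvalue, that it is simple, and that all other eigenvalues exceed it by at least $\gamma_0=1/(2t)$. This proves part 1.

The weight of a polymer depends only on the terms occurring in it. Hence, $\mathcal F_I-\mathcal F_{I\setminus\{a\}}$ is the sum over those clusters that contain an event with index $a$. Each of them has a translate containing this event at time zero, so \eqref{eq:KP} gives part 2. Finally, a cluster that contains $a$ and an index more than $r$ steps away from it has $\|C\|>r$. Part 3 therefore follows from \eqref{eq:KP} as well. \qed

\end{document}
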